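\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[The full prime number race]{The full prime number race has a fair leader, and orderings as rare as $(\varphi(q)!)^{-3/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\done}{\begin{flushright}Q.E.D.\end{flushright}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{complem}{Comparison Lemma}
\newtheorem*{condlem}{Conditioning Lemma}
\newtheorem{denlem}{Density Lemma}

\begin{document}

\begin{abstract}
Assuming the standard hypotheses GRH and LI, every ordering of the prime counts in $n$ reduced residue classes modulo $q$ occurs with positive logarithmic density. These densities have been evaluated only when $n$ is smaller than $\log q$, and the density with which a given class leads only when $n$ is a small power of $q$.

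Under the same hypotheses we treat all $2\le n\le\varphi(q)$. Each class leads with density asymptotic to $1/n$, and we give an asymptotic formula for any fixed number of leading places. Complete orderings have a phase transition at $n\asymp\sqrt{\varphi(q)\log q}$. In the race between all classes, the commonest ordering has density $(\varphi(q)!)^{-1+o(1)}$ and the rarest has density $(\varphi(q)!)^{-3/2+o(1)}$. Our starting point is Harper's ``conditioning and comparison'' method.
\end{abstract}

\maketitle

\section{Introduction}
Let $a_1,\dots,a_n$ be distinct reduced residues modulo $q$. For $1\le k\le n$, write $\delta_k(q;a_1,\dots,a_n)$ for the logarithmic density of the set of $x\ge2$ such that
$$ \pi(x;q,a_1)>\dots>\pi(x;q,a_k)>\pi(x;q,a_j)\qquad\forall\,k<j\le n. $$
Thus $\delta_1$ measures how often $a_1$ leads the race, and $\delta:=\delta_n$ measures how often a complete ordering occurs. We assume throughout the Generalised Riemann Hypothesis (GRH), and the hypothesis (LI) that the multiset of non-negative ordinates of the non-trivial zeros of the $L$-functions modulo $q$ is linearly independent over $\mathbb{Q}$. Rubinstein and Sarnak~\cite{rs} showed that the densities then exist and are positive. As far as we know, the widest range of $n$ in which any of them has been evaluated is that of the following result.

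\begin{thm}[Harper and Lamzouri~\cite{hl}]
Assume GRH and LI. If $2\le n\le\varphi(q)^{1/32}$, then
$$ \delta_1(q;a_1,\dots,a_n)=\frac1n\left(1+O\left(\frac{n^4}{\varphi(q)^{1/8}}+\frac{1}{(n\log q)^{12/25}}\right)\right). $$
\end{thm}

The original race of Shanks and R\'enyi has all $\varphi(q)$ classes competing. In this paper we determine the size of $\delta_1$, and the extreme sizes of $\delta$, for every $n\le\varphi(q)$.

We start from the ``conditioning and comparison'' idea that Harper~\cite{hgp,hpick} developed for Gaussian maxima and Pickands' constants. To estimate the chance that one coordinate is high and the rest lie below it, one first conditions on the high coordinate, and then compares the remaining coordinates with a simpler process. The first step accounts for most of the smallness of the probability, so the second can afford to be crude. Harper and Lamzouri argue in this spirit after replacing the race by a Gaussian vector, and it is the replacement that restricts their range. We shall arrange that the error in the replacement is also multiplied by the small probability that the leaders are high, and depends only logarithmically on the number of other contestants.

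For a non-principal character $\chi$ let $B(\chi):=\sum_\gamma(1/4+\gamma^2)^{-1}$, summed over all zeros $1/2+i\gamma$ of $L(s,\chi)$, and set
$$ r_q(a,b):=\frac{\sum_{\chi\ne\chi_0}B(\chi)\chi(a)\overline{\chi(b)}}{\sum_{\chi\ne\chi_0}B(\chi)}. $$

\begin{thm}
Assume GRH and LI, fix $\epsilon>0$, and let $q$ be large. Uniformly for $2\le n\le\varphi(q)$ and for all $a_1,\dots,a_n$,
$$ \delta_1(q;a_1,\dots,a_n)=\frac1n\left(1+O_\epsilon\left((n\log^2q)^{-1/2+\epsilon}+q^{-1/5+\epsilon}\right)\right). $$
Moreover, for each fixed $k\ge2$, and uniformly for $k\le n\le\varphi(q)$,
$$ \delta_k(q;a_1,\dots,a_n)=\frac{(n-k)!}{n!}\;n^{2\sum_{1\le i<j\le k}r_q(a_i,a_j)}\left(1+O_{k,\epsilon}\left((\log q)^{-1+\epsilon}\right)\right). $$
\end{thm}

So first place is always asymptotically fair. It was shown in~\cite{hl} that the first two places can be biased when $n$ is a small power of $q$. Theorem 2 evaluates this bias, which takes a simple form in the full race.

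\begin{cor}
Assume GRH and LI. Let $q\to\infty$ through primes, and let $c,\bar c$ be the least positive residues of $a_1/a_2$ and $a_2/a_1$. Then
$$ \delta_2(q;a_1,\dots,a_{q-1})\sim\frac1{q^2}\exp\left(-2\Big(\mathbf 1_{c=q-1}\log2+\frac{\Lambda(c)}{c}+\frac{\Lambda(\bar c)}{\bar c}\Big)\right). $$
\end{cor}
For example, when $a$ is leading, the class $-a$ is a quarter as likely as a typical class to be second, and the class $2a$ is half as likely. Theorem 2 and Corollary 1 are proved in \S2.

\vspace{12pt}
We turn to complete orderings. Rubinstein and Sarnak proved that $\delta\to1/n!$ for fixed $n$, and Feuerverger and Martin~\cite{fm} asked what happens when $n$ grows with $q$. Lamzouri~\cite{lam} showed that $\delta\sim1/n!$ for $n=o(\sqrt{\log q})$, and that $\log\delta\sim-\log n!$ for $n\le(1-\epsilon)\log q/\log\log q$. For $\log q\le n\le\varphi(q)$ he obtained the upper bound $\delta\ll_\epsilon q^{-1+\epsilon}$. The first of these ranges was extended to $n=o(\log q/(\log\log q)^4)$ in~\cite{hl}. Ford, Harper and Lamzouri~\cite{fhl} found orderings for which $\log(n!\,\delta)$ has either sign and has size $\gg\min\{n,\varphi(q)^{1/50}\}/\log q$. When $n$ is a power of $q$, we know of no earlier general upper bound of the correct logarithmic order, and no quantitative lower bound valid for all orderings.

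\begin{thm}
Assume GRH and LI. Let $q$ be large, let $2\le n\le\varphi(q)$, and put
$$ \nu:=2+\frac{n}{\sqrt{\varphi(q)\log q}}. $$
Then, taking the maximum and minimum over all $n$-tuples of distinct reduced residues,
$$ \max\delta(q;a_1,\dots,a_n)=\frac{(1+o(1))^n}{n!},\qquad \min\delta(q;a_1,\dots,a_n)=\frac{e^{O(n)}}{n!}\left(\frac{\log\nu}{\nu}\right)^n. $$
Here $o(1)\to0$ as $q\to\infty$, uniformly in $n$, and the implicit constant is absolute.
\end{thm}

In particular, all orderings have density $e^{O(n)}/n!$ if and only if $n\ll\sqrt{\varphi(q)\log q}$. For larger powers of $q$ even the weak relation $\log\delta\sim-\log n!$ fails.

\begin{cor}
Assume GRH and LI. If $n=\varphi(q)^{\beta+o(1)}$ for a fixed $0<\beta\le1$, then
$$ \min\delta(q;a_1,\dots,a_n)=(n!)^{-\max\{1,\,2-1/(2\beta)\}+o(1)}. $$
If $q$ is a large prime and $g$ is a primitive root modulo $q$, then
$$ \delta(q;g,g^2,\dots,g^{q-1})=e^{O(q)}\left(\frac{\log q}{q}\right)^{3q/2}=((q-1)!)^{-3/2+o(1)}. $$
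\end{cor}

These results are proved in \S3. Informally, the transition comes from the failure of the Gaussian approximation. An ordering such as $g,g^2,\dots,g^{q-1}$ needs a few characters to outweigh all the others. The contribution of one character has doubly exponential tails (a phenomenon studied by Montgomery~\cite{mont}), so it cannot be made large at a reasonable cost. The other contributions must therefore all be small, and this produces the factor $(\log\nu/\nu)^n$.

\vspace{12pt}
Several of our tools are borrowed. A Lindeberg argument adapted to moderate deviations was applied to prime races in~\cite{fhl}. We combine that idea with the smoothed maximum used by Chatterjee~\cite{chat} and by Chernozhukov, Chetverikov and Kato~\cite{cck}. The use of the Brascamp--Lieb inequality on the Fourier side follows Ball~\cite{ball} and Rudelson and Vershynin~\cite{rv}. The symmetrisation in \S3.3 imitates the classical lower bound for the Gaussian measure of a shifted symmetric set. We make no attempt to let $k$ grow in Theorem 2, and we do not determine the constant in the term $O(n)$ of Theorem 3.

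\section{Proof of Theorem 2}

\subsection{The random model}
Everything in this subsection is also used in \S3. We write $\varphi=\varphi(q)$ and $\LL=\log q$, and always suppose that $q$ is large. The Euclidean norm is denoted by $|\cdot|$.

For a non-principal $\chi$, of conductor $q_\chi$, put
$$ Z_\chi:=\sum_{\gamma>0}\alpha_\gamma U_\gamma,\qquad\alpha_\gamma:=\frac2{\sqrt{1/4+\gamma^2}}\le4,\qquad V(\chi):=\frac12\sum_{\gamma>0}\alpha_\gamma^2. $$
The sums are over zeros $1/2+i\gamma$ of $L(s,\chi)$, and the $U_\gamma$ (for all $\chi$ and $\gamma$) are independent and uniform on the unit circle. Rubinstein and Sarnak~\cite{rs} proved that the vector with entries $x^{-1/2}(\log x)(\varphi\,\pi(x;q,a)-\pi(x))$ has a limiting logarithmic distribution, namely the law of the vector with entries
$$ -C(a)+\sum_{\chi\ne\chi_0}\re(\chi(a)Z_\chi),\qquad\text{where}\quad C(a):=\sum_{\chi\ne\chi_0,\ \chi^2=\chi_0}\chi(a). $$
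Ties have probability zero, so $\delta_k$ is the probability of the corresponding ordering of these entries. There are $q^{o(1)}$ real characters, so $|C(a)|\le q^{o(1)}$.

Adding the same random variable to every entry changes no ordering, and we use this to complete the set of characters. Choose $\chi_1$ of largest conductor (so $q_{\chi_1}\ge q/2$) with $V(\chi_1)\le V(\overline{\chi_1})$, and let $Z_{\chi_0}$ be an independent copy of $Z_{\chi_1}$. By convention, $\chi_0$ is assigned the conductor, the ordinates and the value of $V$ belonging to $\chi_1$. From now on sums over $\chi$ include $\chi_0$, and the race is between the variables $X_a-C(a)$, where
$$ X_a:=\sum_\chi\re(\chi(a)Z_\chi). $$
We have $B(\chi)=(V(\chi)+V(\overline\chi))/2$, and we take this as the definition of $B(\chi_0)$. Since $\E e^{\re(zU_\gamma)}=I_0(|z|)\le e^{|z|^2/4}$,
\begin{equation}\label{subg}
\E e^{\re(zZ_\chi)}\le e^{V(\chi)|z|^2/2}\qquad\forall\,z\in\C.
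\end{equation}

We need two standard facts about the zeros. First, for $T\ge4$ the number of ordinates in $(0,T]$ is $\frac T{2\pi}\log\frac{q_\chi T}{2\pi e}+O(\log(q_\chi T))$; see Chapter 14 of~\cite{mv}. Hence there is an absolute constant $T_0$ such that $(T,1.1T]$ contains $\asymp T\log(q_\chi T)$ ordinates, and at least three, whenever $T\ge T_0$. It also follows that, for $T\ge2$,
\begin{equation}\label{zeros}
V(\chi)\asymp\log q_\chi,\quad\sum_{0<\gamma\le T}\alpha_\gamma\ll\log T\log(q_\chi T),\quad\sum_{\gamma>T}\alpha_\gamma^2\ll\frac{\log(q_\chi T)}T,
\end{equation}
and that the middle estimate holds with $\asymp$ once $T$ exceeds an absolute constant.

Secondly, if $\chi\ne\chi_0$ is induced by the primitive character $\chi^*$, then
\begin{equation}\label{bform}
B(\chi)=\log\frac{q_\chi}\pi-\gamma_0-(1+\chi(-1))\log2+2\re\frac{L'}L(1,\chi^*)=\log q_\chi+O(\log\LL).
\end{equation}
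Here $\gamma_0$ is Euler's constant, and the last step is Littlewood's bound under GRH; see \S3 of~\cite{fima}. In particular $B(\chi)\le\LL+O(\log\LL)$ and $V(\chi)\le3\LL$ for every $\chi$, including $\chi_0$.

For a uniformly random character, taken for a moment with its true conductor, we have $\log(q/q_\chi)=\sum_{p\mid q}e_p\log p$, where the $e_p$ are independent and $\p(e_p\ge j)\le2p^{-j}$. This sum has mean $\ll\sum_{p\mid q}(\log p)/p\ll\log\LL$, and variance $\ll\sum_{p\mid q}(\log^2p)/p\ll\log^2\LL$. Thus \eqref{bform} gives
\begin{equation}\label{meansq}
\frac1\varphi\sum_\chi(B(\chi)-\LL)^2\ll\log^2\LL,
\end{equation}
the term $\chi_0$ being negligible.

Now $\E X_aX_b=\sum_\chi B(\chi)\chi(a)\overline{\chi(b)}$. So the $X_a$ have common variance $\sigma^2=\varphi(\LL+O(\log\LL))$. Put $Y_j:=X_{a_j}/\sigma$, and let $R=(r_{ij})$ be the covariance matrix of $Y=(Y_1,\dots,Y_n)$. Then $r_{ij}=r_q(a_i,a_j)+O(1/\varphi)$. When $a\ne b$ we may replace $B(\chi)$ by $B(\chi)-\LL$ in the formula for $\E X_aX_b$, so Parseval's identity and \eqref{meansq} yield
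\begin{equation}\label{row}
\sum_{j\ne i}r_{ij}^2\le\rho^2\quad\forall\,i,\qquad\text{for some }\rho\asymp\frac{\log\LL}\LL.
\end{equation}
This is the only information about the correlations that we need.

\subsection{Two comparison lemmas}
Let $G$ be a centred Gaussian vector with covariance matrix $R$, and set $s:=q^{-1/5}$. The first lemma compares $Y$ with $G$ on a polytope. Its error term is small when the polytope lies in an unlikely half-space.

\begin{complem}
Let $F_1,\dots,F_m$ be affine functions on $\R^n$, where $m\le2q$ and $|F_i(y)-F_i(y')|\le2\|y-y'\|_\infty$. Put $\mathcal P(z):=\{y:\max_iF_i(y)\le z\}$. Suppose that $t\in\R^n$ has $\|t\|_1\le\LL$, and that $t\cdot y\ge\tau$ on $\mathcal P(s)$. Then
$$ \p(G\in\mathcal P(-s))-\Delta\le\p(Y\in\mathcal P(0))\le\p(G\in\mathcal P(s))+\Delta, $$
where $\Delta\ll s\LL^5\exp(-\tau+t^TRt/2)$.
\end{complem}

To prove this, let $\beta:=2\log(2q)/s$ and $F:=\beta^{-1}\log\sum_ie^{\beta F_i}$, so that $0\le F-\max_iF_i\le s/2$. Fix a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Then $\Psi:=\psi(F/s)$ lies between the indicator functions of $\mathcal P(0)$ and $\mathcal P(s)$.

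The $j$-th derivative of $F$ in a direction $\eta$ is $\beta^{j-1}$ times the $j$-th cumulant of a random variable bounded by $2\|\eta\|_\infty$. By the chain rule, for $0\le\lambda\le1$ we get
$$ \Big|\frac{d^4}{d\lambda^4}\Psi(y+\lambda\eta)\Big|\ll\beta^4\|\eta\|_\infty^4\mathbf 1_{\mathcal P(s)}(y+\lambda\eta)\le\beta^4\|\eta\|_\infty^4e^{\LL\|\eta\|_\infty}e^{t\cdot y-\tau}. $$
We turn $Y$ into $G$ by replacing the $Z_\chi$, one at a time, by independent rotation invariant complex Gaussians with the same variances. At a given step let $W$ be the sum of all the other summands, and let $\eta$ be the summand coming from $\chi$, in either version. We have $\|\eta\|_\infty\le|Z_\chi|/\sigma$, and \eqref{subg} holds for both versions. Therefore
$$ \E e^{t\cdot W}\le e^{t^TRt/2},\qquad\E\|\eta\|_\infty^4e^{\LL\|\eta\|_\infty}\ll\varphi^{-2}. $$
The two versions of $\eta$ are symmetric and have the same covariance, so their moments agree up to order three. By Taylor's theorem, the step changes the mean of $\Psi$ by $\ll\beta^4\varphi^{-2}\exp(-\tau+t^TRt/2)$. There are $\varphi$ steps and $\beta^4/\varphi\ll s\LL^5$, which gives the upper bound. The lower bound follows by the same argument with $F_i+s$ in place of $F_i$.
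\done

The second lemma says that the lower tail of the maximum decays much as it would for independent variables.

\begin{complem}
For any $J\subseteq\{1,\dots,n\}$ and any real $z$,
$$ \p(Y_j<z\ \forall j\in J)\le\exp\Big(-\frac1{112}\sum_{j\in J}\E(Y_j-z)_+^2\Big). $$
\end{complem}

Suppose that $U$ has finitely many independent coordinates, each in the closed unit disc, and that $\mathcal K$ is closed and convex. Talagrand's convex distance inequality~\cite[Theorem 4.1.1]{tal} implies that $\p(U\in\mathcal K)\,\E\exp(\operatorname{dist}(U,\mathcal K)^2/16)\le1$. So, by Jensen's inequality, $\p(U\in\mathcal K)\le\exp(-\E\operatorname{dist}(U,\mathcal K)^2/16)$.

Keep only the ordinates up to a finite height, so that $Y$ is a real-linear function of $U=(U_\gamma)$. For arbitrary complex $U_\gamma$, orthogonality and the Cauchy--Schwarz inequality give
$$ |Y|^2\le\frac\varphi{\sigma^2}\sum_\chi|Z_\chi|^2\le\frac{6\varphi\LL}{\sigma^2}|U|^2\le7|U|^2. $$
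If $\mathcal K$ is the set on which $Y_j\le z$ for all $j\in J$, it follows that $\operatorname{dist}(U,\mathcal K)^2\ge\frac17\sum_{j\in J}(Y_j-z)_+^2$. This proves the lemma for the truncated sums. These converge to $Y$ in mean square, and the event in the lemma is open, so the inequality passes to the limit.
\done

\subsection{Conditioning on the leaders}
Fix $k\ge1$, on which implicit constants may now depend. Put $\ell:=\log(n\LL)$. Since $\log\LL\le\ell\le2\LL$ we have $\rho\ell\ll\log\ell$, and so
\begin{equation}\label{polyl}
e^{O(\rho\ell)}=\ell^{O(1)}.
\end{equation}
Let $\Omega:=2\ell$ if $k=1$. If $k\ge2$, let $\Omega:=K\log\LL$, where $K=K(k)$ is a large constant to be chosen. We shall confine the leaders to an interval $[v,w]$, where
$$ w:=\sqrt{2\log n+\Omega},\qquad v:=\begin{cases}\sqrt{2\log(n/\ell^4)}&\text{if }n\ge\ell^8,\\-w&\text{if }n<\ell^8.\end{cases} $$
Write $u:=\max\{v,0\}$. In both cases $|v|\le w\ll\sqrt\ell$ and $e^{-u^2/2}\le\ell^8/n$. By \eqref{polyl},
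\begin{equation}\label{tail}
e^{-y^2/2}\le\ell^{O(1)}/n\qquad\text{whenever }y\ge v-O(\rho\sqrt\ell).
\end{equation}
Define
\begin{align*}
\mathcal D(z)&:=\{x\in\R^k:\ x_1\le w+z,\ \ x_{i+1}\le x_i+z\ \forall i<k,\ \ x_k\ge v-z\},\\
\mathcal E(z)&:=\{y\in\R^n:\ (y_1,\dots,y_k)\in\mathcal D(z),\ \ y_j\le y_k+z\ \forall j>k\}.
\end{align*}
Let $R_k$ be the covariance matrix of $(G_1,\dots,G_k)$, and $d_R$ the density of this vector. Let $d_I$ be the standard normal density on $\R^k$, and $\Phi$ the standard normal distribution function. By \eqref{row} we have $R_k^{-1}=I-(R_k-I)+O(\rho^2)$ and $\det R_k=1+O(\rho^2)$. Hence
\begin{equation}\label{ratio}
d_R(x)=d_I(x)\exp\Big(\sum_{i<j\le k}r_{ij}x_ix_j+O(\rho^2\ell)\Big)\qquad\text{if }|x|\ll\sqrt\ell.
\end{equation}

\begin{condlem}
Uniformly for $|z|\le2s$,
$$ \p(G\in\mathcal E(z))=\int_{\mathcal D(0)}d_R(x)\Phi(x_k)^{n-k}\,dx+O\left(\frac{\ell^{O(1)}}{n^k}\Big(s+\frac\rho{\sqrt n}\Big)\right). $$
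\end{condlem}

To see this, {\em condition} on $(G_1,\dots,G_k)=x\in\mathcal D(z)$. All the $x_i$ lie in $[v-2ks,w+2ks]$. For $j>k$ let $\mathbf r_j:=(r_{1j},\dots,r_{kj})^T$ and $\rho_j:=|\mathbf r_j|$, so that $\rho_j\le\rho$ and $\sum_j\rho_j^2\le k\rho^2$ by \eqref{row}. The conditional means of the $G_j$ are $\mathbf r_j^TR_k^{-1}x\ll\rho_j\sqrt\ell$, and their conditional covariances are $r_{jl}-\mathbf r_j^TR_k^{-1}\mathbf r_l$.

After standardising, the conditional probability of $\mathcal E(z)$ is therefore $\p(W_j\le y_j\ \forall j>k)$. Here the $W_j$ are jointly normal with mean zero, variance one and correlations $r'_{jl}$, and
$$ y_j=x_k+O(s+\rho_j\sqrt\ell),\qquad r'_{jl}\ll|r_{jl}|+\rho_j\rho_l\ll\rho\quad(j\ne l). $$
The Cauchy--Schwarz inequality gives $\sum_j\rho_j\ll\rho\sqrt n$ and $\sum_{j<l}|r'_{jl}|\ll\rho n^{3/2}$.

Next we {\em compare} the $W_j$ with independent variables. The normal comparison inequality~\cite[Theorem 4.2.1]{llr} states that
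$$ \Big|\p(W_j\le y_j\ \forall j>k)-\prod_{j>k}\Phi(y_j)\Big|\le\frac1{2\pi}\sum_{j<l}\frac{|r'_{jl}|}{\sqrt{1-(r'_{jl})^2}}\exp\Big(-\frac{y_j^2+y_l^2}{2(1+|r'_{jl}|)}\Big). $$
By \eqref{polyl} and \eqref{tail}, the right hand side is at most $\ell^{O(1)}\rho/\sqrt n$. Using \eqref{tail} again,
$$ \Big|\prod_{j>k}\Phi(y_j)-\Phi(x_k)^{n-k}\Big|\le\sum_{j>k}|\Phi(y_j)-\Phi(x_k)|\le\ell^{O(1)}\Big(s+\frac\rho{\sqrt n}\Big). $$
It remains to integrate over $x$. On $\mathcal D(2s)$ we have $d_R\le\ell^{O(1)}n^{-k}$, by \eqref{polyl}--\eqref{ratio}. This set has volume at most $\ell^{O(1)}$, and the symmetric difference of $\mathcal D(z)$ and $\mathcal D(0)$ has volume at most $s\ell^{O(1)}$. The lemma follows.
\done

\subsection{Putting the pieces together}
Since $|C(a)|/\sigma<s/2$, we have
$$ \p(Y\in\mathcal E(-s))\le\delta_k\le\p(Y\in\mathcal E(s))+P_1+P_2, $$
where
$$ P_1:=\p(Y_1>w,\ \text{and}\ Y_i\ge v-s\ \forall i\le k),\qquad P_2:=\p(Y_j<v+s\ \forall j\ge k). $$
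We claim that
\begin{equation}\label{cut}
P_1+P_2\ll\ell^{K_0}n^{-k}e^{-\Omega/2},
\end{equation}
where $K_0$ depends on $k$ but not on $K$.

For $P_1$, take $t=(w,u,\dots,u,0,\dots,0)$, with $k-1$ entries equal to $u$. Markov's inequality, \eqref{subg} and \eqref{row} give
$$ P_1\ll\exp(-|t|^2+t^TRt/2)\le\exp(-|t|^2/2+k\rho|t|^2). $$
This is acceptable by \eqref{polyl}. The exponent of $\ell$ does not depend on $K$, because $\rho\Omega=o(1)$ when $k\ge2$.

If $n<\ell^8$, then $P_2\le\p(Y_k<-w+s)\ll e^{-w^2/2}$, which is acceptable. If $n\ge\ell^8$, then $v\ge2$. Apply Comparison Lemma 1 to the half-space $y_j\ge v+2/v$, with $t\cdot y=vy_j$ and $\tau=v^2$. It gives
$$ \p(Y_j\ge v+2/v)\ge1-\Phi(v+2/v+s)-O(s\LL^5e^{-v^2/2})\gg v^{-1}e^{-v^2/2}. $$
Thus $\E(Y_j-v-s)_+^2\gg v^{-3}e^{-v^2/2}\gg\ell^{5/2}/n$, and Comparison Lemma 2 shows that $P_2\le e^{-\ell^2}$. This proves \eqref{cut}.

Now apply Comparison Lemma 1 with $\mathcal P(0)=\mathcal E(\pm s)$, with $t\cdot y=u(y_1+\dots+y_k)$, and with $\tau=ku^2-1$. The error is $\Delta\le s\LL^5\ell^{O(1)}n^{-k}$. Together with the Conditioning Lemma, this yields
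\begin{equation}\label{main}
\delta_k=\int_{\mathcal D(0)}d_R(x)\Phi(x_k)^{n-k}\,dx+O\left(\frac{\ell^{K_0}e^{-\Omega/2}}{n^k}+\frac{\ell^{O(1)}}{n^k}\Big(s\LL^5+\frac\rho{\sqrt n}\Big)\right).
\end{equation}

For $n$ independent standard normal variables, the ordering in question has probability $(n-k)!/n!$. The bound \eqref{cut} also holds for these variables, by the same proof, using $\Phi(v+s)^{n-k}\le e^{-\ell^2}$ when $n\ge\ell^8$. Hence
\begin{equation}\label{iid}
\int_{\mathcal D(0)}d_I(x)\Phi(x_k)^{n-k}\,dx=\frac{(n-k)!}{n!}+O\left(\frac{\ell^{K_0}e^{-\Omega/2}}{n^k}\right).
\end{equation}

When $k=1$ we have $d_R=d_I$ and $e^{-\Omega/2}=1/(n\LL)$. Since $\rho\ll\ell/\LL$ and $\ell^{O(1)}\ll_\epsilon(n\LL^2)^\epsilon$, the first part of Theorem 2 follows from \eqref{main} and \eqref{iid}.

When $k\ge2$ we have $x_ix_j=2\log n+O(\log\LL)$ on $\mathcal D(0)$. Indeed $v^2\le x_ix_j\le w^2$ if $n\ge\ell^8$, and otherwise both $w^2$ and $\log n$ are $O(\log\LL)$. So \eqref{ratio} becomes
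$$ d_R(x)=d_I(x)\,n^{2\sum_{i<j\le k}r_q(a_i,a_j)}\Big(1+O\Big(\frac{\log^2\LL}\LL\Big)\Big)\qquad\forall\,x\in\mathcal D(0). $$
By \eqref{polyl}, the power of $n$ here lies between $\ell^{-K_1}$ and $\ell^{K_1}$, for some $K_1$ depending only on $k$. We choose $K=2(K_0+K_1+1)$. Then \eqref{main} and \eqref{iid} give the second part of Theorem 2.
\done

\subsection{Proof of Corollary 1}
Let $q$ be prime. For $\chi\ne\chi_0$, GRH gives $\sum_{m\le y}\Lambda(m)\chi(m)\ll\sqrt y\log^2(qy)$, and so by partial summation
$$ -\frac{L'}L(1,\chi)=\sum_{m<q}\frac{\Lambda(m)\chi(m)}m+O(q^{-1/3}). $$
Inserting this in \eqref{bform} and using orthogonality, we obtain
$$ \frac1\varphi\sum_{\chi\ne\chi_0}B(\chi)\chi(c)=-\mathbf 1_{c=q-1}\log2-\frac{\Lambda(c)}c-\frac{\Lambda(\bar c)}{\bar c}+O(q^{-1/3}). $$
The right hand side is bounded, and the left hand side is $(\LL+O(\log\LL))\,r_q(a_1,a_2)$. Now apply Theorem 2 with $k=2$ and $n=q-1$.
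\done

\section{Proof of Theorem 3}

\subsection{Overview of the argument}
When $n$ is large, a complete ordering is far too rare for Comparison Lemma 1 to be useful. We compare probability densities instead. Put
$$ S:=\sqrt{\varphi\LL},\qquad h:=S\,\frac{\log\nu}\nu,\qquad\text{where }\nu=2+n/S. $$
Let $A$ be any set of $n$ reduced residues, and for $t\in\R^A$ write $\hat t(\chi):=\sum_{a\in A}t_a\chi(a)$. We regard $X=(X_a)$ and $C=(C(a))$ as vectors in $\R^A$. Theorem 3 will follow on integrating the next two estimates over the cone of vectors having a given ordering.

\begin{prop}
Fix $0<\epsilon\le1/2$, let $q$ be large in terms of $\epsilon$, and put $\kappa(y):=\min\{(1+\epsilon)y^2/4,\,2y\}$. Then $X-C$ has a continuous density $f$, and for all $x,t\in\R^A$,
$$ f(x)\le\left(\frac{1+3\epsilon}{2\pi S^2}\right)^{n/2}\exp\Big(-t\cdot(x+C)+\sum_\chi\sum_{\gamma>0}\kappa(\alpha_\gamma|\hat t(\chi)|)\Big). $$
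\end{prop}

\begin{prop}
There is an absolute constant $c_0>0$ such that $f(x)\ge e^{-O(n)}S^{-n}$ whenever $\|x\|_\infty\le c_0h$.
\end{prop}

The proofs use three lemmas, which are proved in the appendix. In these we identify $\C$ with $\R^2$. For $\zeta\in\C^2$ let $M(\zeta):=\E e^{\zeta\cdot U}$, where $U$ is uniform on the unit circle. Let $p_\chi$ be the density of $Z_\chi$. It is rotation invariant, and it is smooth because its Fourier transform $\prod_{\gamma>0}J_0(\alpha_\gamma|\xi|)$ decays faster than any power of $|\xi|$.

\begin{denlem}
With $\epsilon$ and $\kappa$ as above, there exists $D=D(\epsilon)\ge1$ such that
$$ |M(t+i\xi)|\le e^{\kappa(|t|)}\prod_{j=1}^2(1+D\xi_j^2)^{-(1-\epsilon)/(4D)}\qquad\forall\,t,\xi\in\R^2. $$
\end{denlem}

\begin{denlem}
Suppose that $q$ is large and $q_\chi>q^{1/10}$. On the disc $|z|\le5\LL$ the density $p_\chi$ is positive, and both eigenvalues of the Hessian of $-\log p_\chi$ are positive and $\asymp1/\LL$.
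\end{denlem}

\begin{denlem}
There are absolute constants $c_1,T_1>0$ such that, for every $\chi$ and every $T\ge T_1$,
$$ p_\chi(z)\ge e^{-O(T\log(q_\chi T))}\qquad\text{whenever }|z|\le c_1\log T\log(q_\chi T). $$
\end{denlem}

\subsection{Proof of Proposition 1}
We have $t\cdot X=\sum_\chi\re(\hat t(\chi)Z_\chi)$. Put
$$ g_\chi(y):=\prod_{\gamma>0}(1+D\alpha_\gamma^2y^2)^{-(1-\epsilon)/(4D)},\qquad g^*_\chi:=\sqrt{g_\chi g_{\overline\chi}}. $$
For $\xi\in\R^A$ the numbers $\hat\xi(\chi)$ and $\hat\xi(\overline\chi)$ are conjugate. So Density Lemma 1 gives
$$ |\E e^{(t+i\xi)\cdot X}|\le\exp\Big(\sum_\chi\sum_{\gamma>0}\kappa(\alpha_\gamma|\hat t(\chi)|)\Big)\,Q(\xi), $$
where $Q(\xi):=\prod_\chi g_\chi^*(\re\hat\xi(\chi))\,g_\chi^*(\im\hat\xi(\chi))$. By Fourier inversion for the law of $X$ weighted by $e^{t\cdot X}$, it is enough to prove that
\begin{equation}\label{qint}
\int_{\R^A}Q(\xi)\,d\xi\le\left(\frac{2\pi(1+3\epsilon)}{S^2}\right)^{n/2}.
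\end{equation}

We use Ball's form of the Brascamp--Lieb inequality~\cite{ball}. It states that if $\mathbf u_j$ are unit vectors and $b_j>0$, with $\sum_jb_j\mathbf u_j\mathbf u_j^T=I$, then for non-negative functions $f_j$ on $\R$,
$$ \int\prod_jf_j(\mathbf u_j\cdot\xi)^{b_j}\,d\xi\le\prod_j\Big(\int_\R f_j\Big)^{b_j}. $$
Let $\mathbf v$ run through the list of vectors $(\re\chi(a))_{a\in A}$ and $(\im\chi(a))_{a\in A}$, omitting any that vanish. By orthogonality $\sum\mathbf v\mathbf v^T=\varphi I$. So we may take the unit vectors $\mathbf v/|\mathbf v|$, with weights $b=|\mathbf v|^2/\varphi\le1$. The weights belonging to each $\chi$ add up to $n/\varphi$. Since $(1+by)^{1/b}\ge1+y$ for $y\ge0$, we have $g^*_\chi(|\mathbf v|y)^{1/b}\le g^*_\chi(\sqrt\varphi\,y)$. Therefore
\begin{equation}\label{bl}
\int_{\R^A}Q(\xi)\,d\xi\le\varphi^{-n/2}\prod_\chi\Big(\int_\R g_\chi^*\Big)^{n/\varphi}.
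\end{equation}

By concavity, $\log(1+D\alpha_\gamma^2y^2)\ge(\alpha_\gamma^2/16)\log(1+16Dy^2)$. Thus
$$ g_\chi^*(y)\le(1+16Dy^2)^{-(1-\epsilon)B(\chi)/(32D)}. $$
If $|B(\chi)-\LL|\le\sqrt\LL$, it follows that $\int g_\chi^*\le(1+o(1))\sqrt{2\pi/((1-\epsilon)\LL)}$. By \eqref{meansq}, this covers all but $O(\varphi\log^2\LL/\LL)$ of the characters.

For the others, note that every $\chi$ has at least $8D$ positive ordinates below a height depending only on $D$. So $g_\chi(y)\ll_\epsilon(1+y^2)^{-1}$, and $\int g_\chi^*\ll_\epsilon1$. The geometric mean of all the integrals is therefore still at most $(1+o(1))\sqrt{2\pi/((1-\epsilon)\LL)}$. As $1/(1-\epsilon)\le1+2\epsilon$, the bound \eqref{qint} follows from \eqref{bl}.
\done

\subsection{Proof of Proposition 2}
We first compare a shifted density with a centred log-concave one. Let $\mathcal X$ be a set of characters for which the map
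$$ \mathcal M:\C^{\mathcal X}\to\R^A,\qquad(\mathcal Mz)_a:=\sum_{\chi\in\mathcal X}\re(\chi(a)z_\chi), $$
is onto. For a constant $J$ depending only on $\mathcal M$, the vector $\mathcal MZ$ has the density
$$ f_{\mathcal X}(\mathcal Mz)=J\int_{\ker\mathcal M}\prod_{\chi\in\mathcal X}p_\chi(z_\chi+y_\chi)\,dy. $$
Fix $z$. Suppose we have numbers $\theta_\chi$, and even log-concave probability densities $\tilde p_\chi$ on $\C$ with second moments $O(\LL)$, such that
\begin{equation}\label{aff}
\sqrt{p_\chi(z_\chi+y)\,p_\chi(z_\chi-y)}\ge e^{-\theta_\chi}\tilde p_\chi(y)\qquad\forall\,y\in\C.
\end{equation}
We claim that then
\begin{equation}\label{shift}
f_{\mathcal X}(\mathcal Mz)\ge e^{-\sum_\chi\theta_\chi-O(n)}S^{-n}.
\end{equation}

Indeed, the integral over $\ker\mathcal M$ is unchanged when $y$ is replaced by $-y$. Averaging the two forms and using the arithmetic--geometric mean inequality, we get $f_{\mathcal X}(\mathcal Mz)\ge e^{-\sum\theta_\chi}\tilde f(0)$, where $\tilde f$ is defined like $f_{\mathcal X}$ but from the $\tilde p_\chi$. Marginals of log-concave functions are log-concave (Pr\'ekopa~\cite{prek}), and $\tilde f$ is even, so $\tilde f$ is largest at the origin. Its second moment is $O(nS^2)$. Hence half of its mass lies in a ball of radius $O(S\sqrt n)$, which has volume at most $e^{O(n)}S^n$. This proves \eqref{shift}.

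Call $\chi\ne\chi_0$ {\em exceptional} if it is real or if $q_\chi\le q^{1/10}$, and call all other characters (including $\chi_0$) {\em regular}. By the divisor bound there are at most $q^{1/8}$ exceptional characters. Also, \eqref{subg} and $V(\chi)\le3\LL$ give
\begin{equation}\label{trunc}
\p(|Z_\chi|>4\LL)\le4e^{-4\LL/3}\le1/q\qquad\forall\,\chi.
\end{equation}

Let $c_0$ be small in terms of $c_1$ and $T_1$. For the regular characters we shall take $z_\chi=\overline{\widehat{x'}(\chi)}/\varphi$, for some $x'\in\R^A$ with $\|x'\|_\infty\le3c_0h$. Since $n\le\nu S$, the triangle inequality and Parseval's identity give
\begin{equation}\label{zb}
|z_\chi|\le3c_0\LL\log\nu,\qquad\sum_{\chi\text{ regular}}|z_\chi|^2\le n\LL\Big(\frac{\log\nu}\nu\Big)^2.
\end{equation}
We check \eqref{aff} for these characters.
\begin{itemize}
\item If $|z_\chi|\le\LL$, let $\tilde p_\chi$ be $p_\chi$ conditioned on the disc $|y|\le4\LL$. This is log-concave by Density Lemma 2. As $p_\chi$ is even, the same lemma shows that on this disc the left side of \eqref{aff} is at least $p_\chi(y)e^{-O(|z_\chi|^2/\LL)}$. By \eqref{trunc} we can take $\theta_\chi\ll|z_\chi|^2/\LL+1/q$.
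\item If $|z_\chi|>\LL$, let $\tilde p_\chi$ be uniform on the unit disc. By \eqref{zb} we have $\log\nu>1/(3c_0)$, so $\nu\ge T_1$. We also have $|z_\chi|+1\le c_1\log\nu\log(q_\chi\nu)$. Density Lemma 3, with $T=\nu$, lets us take $\theta_\chi\ll\nu\LL\le\nu|z_\chi|^2/\LL$.
\end{itemize}
By \eqref{zb}, it follows that
\begin{equation}\label{cost}
\sum_{\chi\text{ regular}}\theta_\chi\ll1+n\,\frac{\log^2\nu}\nu\ll n.
\end{equation}
Now let $\|x\|_\infty\le c_0h$. The treatment of the exceptional characters depends on $n$.

Suppose first that $n>\sqrt q$. Let $\mathcal X$ consist of all characters. Put $z_\chi=\overline{\hat x(\chi)}/\varphi$ for every $\chi$, except that we add $1$ when $\chi$ is real and non-principal. Orthogonality shows that $\mathcal M$ is onto and that $\mathcal Mz=x+C$. For exceptional $\chi$ we have
$$ |z_\chi|+1\le c_0\LL^2+2\le c_1\LL^2/100. $$
So Density Lemma 3, with $T=q^{1/10}$, gives \eqref{aff} with $\tilde p_\chi$ uniform on the unit disc and $\theta_\chi\ll q^{1/10}\LL$. These numbers add up to $O(q^{1/8+1/10}\LL)=O(n)$. The required bound follows from \eqref{shift} and \eqref{cost}.

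Suppose next that $n\le\sqrt q$, so that $\nu\le3$ and $h\asymp S$. Let $\mathcal X$ consist of the regular characters, and condition on the exceptional $Z_\chi$. By \eqref{trunc}, with probability at least $1/2$ they all have modulus at most $4\LL$. In that case $X-C=\mathcal MZ+x^0$, for a fixed vector $x^0$ with $\|x^0\|_\infty\le5\LL q^{1/8}\le c_0h/2$.

The linear map $x'\mapsto\mathcal M\big(\overline{\widehat{x'}}/\varphi\big)$ differs from the identity by a matrix whose entries have size at most $q^{1/8}/\varphi$. This matrix has norm at most $nq^{1/8}/\varphi\le1/2$ with respect to $\|\cdot\|_\infty$. Hence $\mathcal M$ is onto, and we can solve $\mathcal Mz=x-x^0$ with $z=\overline{\widehat{x'}}/\varphi$ and $\|x'\|_\infty\le3c_0h$. By \eqref{shift} and \eqref{cost}, the conditional density of $X-C$ at $x$ is at least $e^{-O(n)}S^{-n}$. We then average over the exceptional $Z_\chi$.

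In both cases the bound holds for $f$ almost everywhere on the cube, and so everywhere on it by continuity.
\done

\subsection{Deduction of Theorem 3 and Corollary 2}
We begin with the maximum. It is at least $1/n!$, since the densities of the orderings of $A$ add up to $1$. For the upper bound, the double sum in Proposition 1 is at most
$$ \frac{1+\epsilon}2\sum_\chi V(\chi)|\hat t(\chi)|^2=\frac{1+\epsilon}2\sum_\chi B(\chi)|\hat t(\chi)|^2\le\frac{1+2\epsilon}2S^2|t|^2. $$
Since $|C|^2\le nq^{o(1)}$, we also have $|t\cdot C|\le\epsilon S^2|t|^2/2+\epsilon n$. Take $t=x/((1+3\epsilon)S^2)$. We find that $f$ is at most $e^{\epsilon n}(1+3\epsilon)^n$ times the density of $n$ independent centred normal variables of variance $(1+3\epsilon)S^2$. Thus $\delta\le e^{4\epsilon n}/n!$ for every ordering, and $\epsilon$ is arbitrary.

Every ordering occupies a fraction $1/n!$ of the cube $\|x\|_\infty\le c_0h$. So Proposition 2 gives the lower bound
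\begin{equation}\label{lower}
\delta\ge\frac{e^{-O(n)}}{n!}\Big(\frac hS\Big)^n=\frac{e^{-O(n)}}{n!}\Big(\frac{\log\nu}\nu\Big)^n.
\end{equation}

It remains to find an ordering that attains this. If $n\le S$ then $\nu\le3$, and it suffices that $\min\delta\le1/n!$. So let $n>S$. Suppose that we have a tuple $a_1,\dots,a_n$, and a real function $\lambda$ supported on it, such that
\begin{equation}\label{lam}
\sum_\chi|\hat\lambda(\chi)|\le2\varphi,\qquad\max_\chi|\hat\lambda(\chi)|\le n/2.
\end{equation}
Suppose also that the partial sums $\Sigma_j:=\lambda(a_1)+\dots+\lambda(a_j)$ are positive for $1\le j<n$, and that $\Sigma_n=0$.

Apply Proposition 1 with $\epsilon=1/2$ and $t=(\lambda\pm\mathbf 1_{a_n})/h$. Then $|\hat t(\chi)|\le n/h\le\nu^2$, and $\sum_\chi|\hat t(\chi)|\le3\varphi/h$. For $0\le y\le\nu^2$, the estimates \eqref{zeros} give
$$ \sum_{\gamma>0}\kappa(\alpha_\gamma y)\ll y\sum_{0<\gamma\le\nu^2}\alpha_\gamma+y^2\sum_{\gamma>\nu^2}\alpha_\gamma^2\ll y\LL\log\nu. $$
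Moreover $|t\cdot C|\le\sum_\chi|\hat t(\chi)|$. Hence the double sum and $t\cdot C$ are both $\ll(\varphi\LL\log\nu)/h=\nu S\le3n$. Choosing the better of the two signs, and writing $x_j=x_{a_j}$, we conclude that
$$ f(x)\le e^{O(n)}S^{-n}\exp\Big(-\frac{\lambda\cdot x+|x_n|}h\Big). $$
Now $\lambda\cdot x=\sum_{j<n}\Sigma_j\,(x_j-x_{j+1})$. Integrating over $x_1>\dots>x_n$, with $x_n$ and the gaps as variables, gives
\begin{equation}\label{upper}
\delta(q;a_1,\dots,a_n)\le e^{O(n)}\Big(\frac hS\Big)^n\prod_{j=1}^{n-1}\Sigma_j^{-1}.
\end{equation}
We therefore need an example in which $\prod_j\Sigma_j\ge e^{-O(n)}n!$.

Let $m:=\lfloor n/5\rfloor$, and let $H$ be a subgroup of $(\mathbb Z/q\mathbb Z)^\times$ that is maximal subject to $|H|\le m$. Pick $g\notin H$. By maximality, the order of $g$ modulo $H$ exceeds $N:=\lfloor m/|H|\rfloor$. So $P:=\bigcup_{0\le j<N}g^jH$ has between $m/2$ and $m$ elements. Define
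$$ \mu(a):=\frac1{|P|}\#\{(b,b')\in P^2:\ b/b'=a\}. $$
Then $\sum_a\mu(a)=|P|$, and $0\le\hat\mu(\chi)\le|P|$, and $\sum_\chi\hat\mu(\chi)=\varphi\mu(1)=\varphi$. The support of $\mu$ is $\bigcup_{|j|<N}g^jH$. It has at most $2m$ elements, and the set of their ratios has at most $4m<\varphi$ elements. Choose $c$ outside this set of ratios, and put
$$ \lambda(a):=\mu(a)-\mu(a/c). $$
The two terms have disjoint supports, and \eqref{lam} holds.

Let $a_1,\dots,a_n$ be any $n$ classes that include the support of $\lambda$, listed so that $\lambda(a_j)$ is non-increasing. Then $\Sigma_j$ is concave in $j$, vanishes at $j=0$ and $j=n$, and has maximum $|P|\gg n$. Hence $\Sigma_j\gg j(n-j)/n$, and $\prod_{j<n}\Sigma_j\ge e^{-O(n)}n!$. This completes the proof of Theorem 3.

The first part of Corollary 2 follows by Stirling's formula. For the second part take $n=q-1$, $a_j=g^j$ and $\lambda(g^j)=\sin((2j-1)\pi/n)$. Then $\hat\lambda$ vanishes except at two characters, where it has modulus $n/2$, so \eqref{lam} holds. Also $\Sigma_j=\sin^2(\pi j/n)/\sin(\pi/n)$. Since $\prod_{j=1}^{n-1}\sin(\pi j/n)=n2^{1-n}$, we again have $\prod_{j<n}\Sigma_j\ge e^{-O(n)}n!$. Finally $h/S\asymp\LL^{3/2}/\sqrt q$, so \eqref{lower} and \eqref{upper} give the stated estimate.
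\done

\appendix

\section{Proofs of the density lemmas}
We shall use three properties of $M$, valid for $t,\xi\in\R^2$ with $\xi\ne0$:
\begin{equation}\label{mprops}
M(t)\le e^{\min\{|t|^2/4,\,|t|\}},\qquad|M(t+i\xi)|<M(t),\qquad|M(t+i\xi)|\ll e^{|t|}|\xi|^{-1/2}.
\end{equation}
The first holds because $M(t)=I_0(|t|)$, and the second because $e^{i\xi\cdot U}$ is not almost surely constant. For the third, van der Corput's lemma shows that the integral of $e^{i\xi\cdot U}$ over any arc is $O(|\xi|^{-1/2})$. We then integrate by parts, noting that $e^{t\cdot U}$ has maximum and total variation $O(e^{|t|})$ on the circle.

\subsection{Proof of Density Lemma 1}
Near the origin, Taylor expansion gives
$$ \log|M(t+i\xi)|=\frac{|t|^2-|\xi|^2}4+O(|t|^4+|\xi|^4). $$
So $|M(t+i\xi)|\le e^{\kappa(|t|)-(1-\epsilon)|\xi|^2/4}$ on some open neighbourhood $\mathcal N$ of the origin. Since $D^{-1}\log(1+D\xi_j^2)\le\xi_j^2$, the lemma holds on $\mathcal N$ for every $D$.

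Outside $\mathcal N$, consider the continuous function $|M(t+i\xi)|e^{-\kappa(|t|)}$. By \eqref{mprops} it is strictly less than $1$. As $\kappa(y)\ge2y-4$, it is also $\ll e^{-|t|}\min\{1,|\xi|^{-1/2}\}$. By compactness it is therefore at most $(2+|\xi|^2)^{-c}$ outside $\mathcal N$, for some $c=c(\epsilon)>0$. On the other hand, the product in the lemma is at least $(2+|\xi|^2)^{-(1+2\log D)/(2D)}$. It suffices to take $D$ large in terms of $c$.
\done

\subsection{Proof of Density Lemma 2}
For $t\in\R^2$, tilt the probability measure by $e^{t\cdot Z_\chi}$. The $U_\gamma$ remain independent, and the mean of $Z_\chi$ points in the direction of $t$. Its modulus is
$$ \sum_{\gamma>0}\alpha_\gamma\frac{I_0'}{I_0}(\alpha_\gamma|t|). $$
This is continuous in $t$ and vanishes at $t=0$. For large $|t|$ it is $\gg\sum_{0<\gamma\le|t|}\alpha_\gamma\gg\LL\log|t|$. So each $z$ with $|z|\le5\LL$ is the tilted mean for some $t$ with $|t|\ll1$. Fix such $z$ and $t$.

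Under the tilt, each $U_\gamma$ has density $\asymp1$ with respect to the uniform measure. Hence the covariance matrix $\Gamma$ of $Z_\chi$ has both eigenvalues $\asymp V(\chi)\asymp\LL$. The vector $W:=\Gamma^{-1/2}(Z_\chi-z)$ is a sum of independent centred terms of size $O(\LL^{-1/2})$, and has identity covariance. By the central limit theorem, its characteristic function tends pointwise to $e^{-|\xi|^2/2}$ along any sequence of $q,\chi,z$ as in the lemma with $q\to\infty$.

We next dominate this characteristic function. For $t'$ in any fixed bounded set, there is $c>0$ such that
$$ |M(t'+i\xi)|/M(t')\le(1+|\xi|^2)^{-c}\qquad\forall\,\xi\in\R^2. $$
For small $\xi$ this follows by Taylor expansion, because the tilted covariance of $U$ is non-degenerate. For other $\xi$ it follows from \eqref{mprops} and compactness. Apply this bound to the $\gg\LL$ ordinates in $(T_0,1.1T_0]$. For some absolute $c'>0$ and large $q$, the characteristic function of $W$ has modulus at most
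$$ (1+c'|\xi|^2/\LL)^{-c'\LL}\le(1+c'^2|\xi|^2/3)^{-3}. $$

By Fourier inversion and dominated convergence, the density of $W$ and its first two derivatives at $0$ tend to those of the standard normal density. Tilting changes $\log p_\chi$ only by an affine function. Therefore $p_\chi(z)>0$, and the Hessian of $-\log p_\chi$ at $z$ is $\Gamma^{-1/2}(I+o(1))\Gamma^{-1/2}$. This holds along every sequence, and hence uniformly.
\done

\subsection{Proof of Density Lemma 3}
Let $U,U',U''$ be independent and uniform on the circle, and let $\alpha',\alpha''\in[0.9\alpha,\alpha]$. The squared modulus of $\alpha U+\alpha'U'$ is distributed as $\alpha^2+\alpha'^2+2\alpha\alpha'\cos\vartheta$, with $\vartheta$ uniform. So $\alpha U+\alpha'U'$ has planar density at least $1/(2\pi^2\alpha^2)$ on the annulus $0.1\alpha<|z|<1.9\alpha$. It follows that $\alpha U+\alpha'U'+\alpha''U''$ has at least this density on the disc $|z|\le\alpha/2$. In particular, if $|y|\le\alpha/4$, its density is at least $1/(32\pi)$ times the uniform probability density on the disc with centre $y$ and radius $\alpha/4$.

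In each interval $(1.1^jT_0,1.1^{j+1}T_0]$ contained in $(T_0,T]$, group the ordinates into triples, leaving at most two over. Suppose there are $m$ triples in all, with largest weights $\alpha^{(1)},\dots,\alpha^{(m)}$, and put $\omega:=\sum_i\alpha^{(i)}\le4m$. The zero counting estimates in \S2.1 show that, if $T_1$ is large,
$$ m\ll T\log(q_\chi T),\qquad\omega\gg\log T\log(q_\chi T). $$

Any $y$ with $|y|\le\omega/4$ can be written as $\sum_iy_i$, with $|y_i|\le\alpha^{(i)}/4$. The convolution of the uniform densities on the discs with centres $y_i$ and radii $\alpha^{(i)}/4$ is log-concave, symmetric about $y$, and supported on a disc of radius $\omega/4$. So its value at $y$ is at least $16/(\pi\omega^2)$. The total contribution of the triples to $Z_\chi$ therefore has density at least
$$ (32\pi)^{-m}\frac{16}{\pi\omega^2}\ge e^{-O(m)} $$
throughout the disc $|y|\le\omega/4$.

The rest of $Z_\chi$ is independent of the triples, and has mean square at most $2V(\chi)\ll\log q_\chi$. If $T_1$ is large, it has modulus at most $\omega/8$ with probability at least $1/2$. Hence $p_\chi(z)\ge e^{-O(m)}$ for $|z|\le\omega/8$, as required.
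\done

\end{document}
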